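# Superdiffusivity and scaling relations for oriented percolation in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Supercritical oriented percolation in two dimensions has Gaussian fluctuations. We show how this behaviour breaks down at the critical point. At $p_c$ the right edge has variance at least $n^{1+\varepsilon}$, and it satisfies no central limit theorem under any normalization. Near $p_c$ we prove Kesten-type scaling relations, up to constant factors, for the percolation probability, the edge speed, the edge diffusion constant and the susceptibility. We deduce that the diffusion constant diverges polynomially as $p\downarrow p_c$, and that $\theta(p)\ge c(p-p_c)^{1-\varepsilon}$.

## 1. Introduction

Let $\mathbb L=\{(x,n)\in\mathbb Z^2:x+n\text{ even}\}$. Each oriented edge $(x,n)\to(x\pm1,n+1)$ is open with probability $p$, independently. Write $\ell_n$ for level $n$, and $\to$ for connection by an open oriented path. Put
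$$\xi_n=\{x:0\to(x,n)\},\qquad \tau=\min\{n:\xi_n=\emptyset\},\qquad \theta_n(p)=\mathbb P_p(0\to\ell_n),$$
$$\theta(p)=\lim_n\theta_n(p),\qquad \chi(p)=\sum_n\mathbb E_p|\xi_n|.$$
Let $\zeta_n$ be the set reached at time $n$ from $(-\infty,0]\times\{0\}$. The *right edge* is $r_n=\max\zeta_n$. It equals $\max\xi_n$ whenever $\xi_n\ne\emptyset$. Let $V_p(m,n)$ and $H_p(m,n)$ be the probabilities that $[0,m]\times[0,n]$ is crossed by an open path from bottom to top, and from left to right.

### Previous results

For $p>p_c$ the edge has a speed $\alpha(p)=\lim r_n/n=\inf\mathbb E_pr_n/n>0$ [D80, D84]. Moreover $(r_n-\alpha n)/\sqrt n\Rightarrow\mathcal N(0,\sigma^2(p))$ [GP, Ku]. Tzioufas [T] gave a central limit theorem for $|\xi_n|$, with random centering.

Much less is known at and near $p_c$. Duminil-Copin, Tassion and Teixeira [DTT, Theorem 1.3] proved that there are integers $w_n$ and $c_0>0$ such that, for large $n$,
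$$\min\{V_{p_c}(w_n,3n),H_{p_c}(3w_n,n)\}\ge c_0,\qquad \max\{V_{p_c}(3w_n,n),H_{p_c}(w_n,3n)\}\le1-c_0.\tag{1.1}$$
The sequence $w_n$ is the typical width of a critical cluster of height $n$. Building on Durrett, Schonmann and Tanaka [DST], they showed that
$$cn^{2/5}\le w_n\le n^{1-c}.$$
To my knowledge these are still the best bounds; see [LV] for a recent use. The mean-field exponent is $1/2$, and the numerical value is about $0.633$.

Sakai [S] used (1.1) to prove the hyperscaling relation $\mathbb E_{p_c}|\xi_n|\asymp w_n\theta_n(p_c)^2$. For the scaling relations involving $p\ne p_c$, Durrett and Tanaka [DuT] proved one-sided inequalities. For unoriented planar percolation, the scaling relations are due to Kesten [Ke], and strict inequalities such as $\beta<1$ to Kesten and Zhang [KZ].

### New results

Constants $c,C,\varepsilon>0$, and those implicit in $\asymp$, do not depend on the scales or on $p$. The parameter $p$ ranges over a small fixed neighbourhood of $p_c$.

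**Theorem 1 (the critical point).** Let $p=p_c$.

(a) For $m\le n$ we have $w_n/w_m\ge c(n/m)^{1/2+\varepsilon}$. In particular $\operatorname{Var}(r_n)\asymp w_n^2\ge cn^{1+2\varepsilon}$.

(b) For $x\ge0$ we have $\mathbb P(r_n\ge xw_n)\le C\exp(-cx^{2+\varepsilon})$. No affine normalization of $r_n$ converges to a nondegenerate Gaussian law, even along a subsequence.

(c) $\mathbb E|\xi_n|\ge cn^{\varepsilon}$.

A finite-size length $L(p)$ is defined in Section 2. Part (a) below identifies it with the usual correlation length in time.

**Theorem 2 (scaling relations).** Let $p\neq p_c$ and $L=L(p)$.

(a) The lower and upper limits of $-\frac1n\log\mathbb P_p(n<\tau<\infty)$ are both $\asymp1/L$.

(b) $\theta_n(p)\asymp\theta_n(p_c)$ for all $n\le L$.

(c) If $p>p_c$, then
$$\theta(p)\asymp\theta_L(p_c),\qquad\alpha(p)\asymp\frac{w_L}{L},\qquad\sigma^2(p)\asymp\frac{w_L^2}{L}.$$

(d) If $p<p_c$, then $\chi(p)\asymp L\,w_L\,\theta_L(p_c)^2$.

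**Theorem 3 (non-mean-field behaviour).** For $p>p_c$,
$$\theta(p)\ge c(p-p_c)^{1-\varepsilon}\qquad\text{and}\qquad\sigma^2(p)\ge c(p-p_c)^{-\varepsilon}.$$

Suppose that exponents exist, with $\theta_n(p_c)\approx n^{-\delta}$, $w_n\approx n^{1/z}$ and $L(p_c\pm h)\approx h^{-\nu_\pm}$. The theorems then give
$$z<2,\qquad\beta=\delta\nu_+<1,\qquad\gamma=(1+1/z-2\delta)\nu_-.$$
The last identity is also indicated in a remark in [S]. We do not prove that the exponents exist or that $\nu_+=\nu_-$, and $\varepsilon$ is not explicit.

### Method

A change of the configuration in one time strip has an effect on $\mathbb Er_n$ that does not fade as $n$ grows. This is a multiscale version of a translation argument of Durrett [D80], and we use it twice.

First, edges at distance about $w_m$ *behind* the front contribute at least $cw_m^2/m$ per unit time to $\operatorname{Var}(r_n)$. Contributions of different scales are orthogonal. Hence $w_n^2/n\ge c\sum_mw_m^2/m$, summed over dyadic $m\le n$, and this forces polynomial growth.

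Second, the effects of changing $p$ in different strips add up linearly, while $w_n$ is sublinear. So changing $p$ has little effect far below $L(p)$. This replaces the separation of arms used in [Ke, DMT].

## 2. Crossing and arm estimates

### Conventions

Paths are oriented. The *duration* of a path is its number of steps, and its *extent* is its horizontal diameter. "Dyadic" means a power of $2$. We use the Harris and BK inequalities, and the symmetries given by reflection and time reversal. Boxes with disjoint interiors share no edge.

Two paths cannot exchange their left-right order without meeting. This gives the following switching rule.

**(Sw)** If two open paths cross a box vertically, and the box is crossed horizontally in both directions, then an open path in the box leads from the first to the second.

Indeed, if the two paths do not meet, one of the horizontal crossings meets the first and later the second.

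Call a box *$(u,h)$-quiet* if it contains no open path of extent at least $u$ or of duration at least $h$. This is a decreasing event, and it has the following consequence.

**(Q)** If $[x-u,y+u]\times[s,s+h]$ is $(u,h)$-quiet, then no open path from $\ell_s$ to $\ell_{s+h}$ visits $[x,y]$.

Besides (1.1) we use two results of [DTT], numbered as in the arXiv version. Non-integer box sizes are rounded up.

* **RSW** [DTT, Theorem 2.1]. There are $\kappa\in(0,1)$ and an increasing homeomorphism $g$ of $[0,1]$ such that, for all $p$ and all large $m,n$,
$$\min\{V_p(m,3n),H_p(3m,n)\}\ge g\big(\min\{V_p(m,0.8\kappa n),H_p(0.8m,\kappa n)\}\big).$$
* **Finite-size criteria** [DTT, Lemma 3.1]. There is $\eta_0>0$ such that $\min\{V_p(m,2n),H_p(2m,n)\}>1-\eta_0$ implies $p>p_c$, and $\max\{V_p(2m,n),H_p(m,2n)\}<\eta_0$ implies $p<p_c$.

Fix a large $N_0$, and fix $\eta<\eta_0/2$ small enough for the two block arguments of Section 6. Define $L(p)$ as the least dyadic $n\ge N_0$ for which some $m\ge N_0$ satisfies
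$$\begin{aligned}\min\{V_p(m,3n),H_p(3m,n)\}&>1-\eta&&\text{if }p>p_c,\\ \max\{V_p(3m,n),H_p(m,3n)\}&<\eta&&\text{if }p<p_c.\end{aligned}\tag{2.1}$$
Put $L(p_c)=\infty$. For given $n$, only boundedly many $m$ can satisfy (2.1). The finite-size criteria and continuity in $p$ therefore give $L(p)\to\infty$ as $p\to p_c$.

A product measure is *admissible* if its parameters lie between $p$ and $p_c$ and are constant on each row of edges.

**Lemma 4.** There is $a>0$ such that, for $m\le n$,
$$c(n/m)^a\le w_n/w_m\le C(n/m)^{1-a}.\tag{2.2}$$
For every $K\ge1$, every admissible measure and $n_K\le n\le L(p)$, the following hold.

**(B1)** A box of width $\le Kw_n$ and height $\ge n/K$ is crossed in a given horizontal direction with probability $\ge c_K$. A box of width $\ge w_n/K$ and height $\le Kn$ is crossed vertically with probability $\ge c_K$.

**(B2)** For $X,Y\ge1$, a box of size $Xw_n\times Yn$ is $(w_n/K,n/K)$-quiet with probability $\ge c_K^{XY}$.

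**(B3)** A box of width $xw_n$ and height $\le n$ is crossed horizontally with probability $\le Ce^{-cx}$. It fails to be crossed vertically with probability $\le Ce^{-cx}$. This holds for all $1\le n\le L(p)$.

**(B4)** Consider boxes of width $m$ and height in $[n/K,Kn]$, with $n$ large. As $m/w_n\to\infty$, their vertical and horizontal crossing probabilities tend uniformly to $1$ and $0$. As $m/w_n\to0$, they tend uniformly to $0$ and $1$.

*Proof.* These are consequences of [DTT], and the arguments follow that paper. We use two devices.

*Chaining.* Let $k,x_0,x_1,\dots$ be even, with $|x_{j+1}-x_j|\le2m$. Suppose each box $R_j=[x_j,x_j+m]\times[2jk,(2j+3)k]$ is crossed vertically. Suppose also that the box of width $3m$, with left side $\min(x_j,x_{j+1})$ and time span $[(2j+2)k,(2j+3)k]$, is crossed in both horizontal directions. By (Sw), one open path runs through $R_0,R_1,\dots$. By Harris' inequality, each step costs at most a factor $V_p(m,3k)H_p(3m,k)^2$.

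*Covering.* Let $u,h$ be large, with $1.1u\le u'\le3u$ and $1.1h\le h'\le3h$. An open path of extent $\ge u'$ or duration $\ge h'$ contains a horizontal crossing of a $u\times h'$ box or a vertical crossing of a $u'\times h$ box. These boxes can be taken from a fixed grid of mesh about $u/100\times h/100$. To see this, stop the path when its extent reaches $1.05u$ or its duration reaches $1.05h$. A region of size $Xu\times Yh$ involves at most $CXY$ such boxes.

*Step 1: $p=p_c$.* Cutting a box into disjoint pieces gives $H(2jm,n)\le H(m,n)^j$ and $V(m,2jn)\le V(m,n)^j$. With (1.1), the first inequality gives $w_m\le Cw_n$ for $m\le3n$. The second gives $w_N>3w_n$ for $N\ge Cn$. This is (2.2) with some finite exponent in place of $1-a$.

Let $k$ be a small multiple of $n$, depending on $K$. Covering with $(u,u',h,h')=(w_k,3w_k,k,3k)$, together with Harris' inequality, gives (B2). A straight chain gives the vertical half of (B1). Cutting a box into independent columns then gives (B3). In particular $|r_n|/w_n$ has uniformly exponential tails.

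A chain moving to the right with $k\approx n/20$ gives the first bound below. Applying (Q) to $[-w_n,0]$ gives the second:
$$\mathbb P(r_n\ge cw_n)\ge c,\qquad\mathbb P(r_n\le-cw_n)\ge c.\tag{2.3}$$
Restarting from the half-line $(-\infty,r_n]$ gives $r_{2n}\le r_n+r_n'$, where $r_n'$ is an independent copy of $r_n$. Since $(x+y)^+\le x^++y^+-\min(x^+,y^-)$ and $\mathbb Er_n^+\asymp w_n$, we get $\mathbb Er_{2n}^+\le(2-c)\mathbb Er_n^+$. This proves (2.2).

A chain at scale $k$ moves at speed $w_k/k\ge c(n/k)^aw_n/n$. Taking $n/k$ to be a large constant gives the horizontal half of (B1). Finally, (B4) follows from (B1) and (B2) by cutting a wide box into columns and a narrow box into slabs.

*Step 2: $p\neq p_c$.* By monotonicity it suffices to prove (B2) for $\mathbb P_p$ when $p>p_c$, and (B1) when $p<p_c$. Then (B3) and (B4) follow as before. For large dyadic $k<L(p)$, put $v(m)=V_p(m,0.8\kappa k)$ and $h(m)=H_p(0.8m,\kappa k)$.

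Let $p>p_c$, and define $\eta'$ by $g(1-\eta')=1-\eta$. Take the least $m$ with $v(m)>1-\eta'$. It is large when $k$ is large. Since (2.1) fails at scale $k$, RSW gives $h(m)\le1-\eta'$. Also $v(m-1)\le1-\eta'$. Both bounds persist at $p_c$, so $m\asymp w_k$ by Step 1. Covering with these two boxes gives (B2).

Let $p<p_c$, and take the least $m$ with $v(m)\ge\eta'$, where now $\eta'$ is a small constant. If $h(m)<\eta'$, covering and a union bound would give (2.1) at scale $k$. So $h(m)\ge\eta'$, and RSW gives $V_p(m,3k),H_p(3m,k)\ge g(\eta')$. These bounds persist at $p_c$, so $m\asymp w_k$. Chaining gives (B1). ∎

For $p\ge p_c$, (B1) holds at all large scales, by monotonicity. From now on we replace $w_n$ by a comparable nondecreasing sequence of positive even integers. Put $\Lambda_k=[-w_k,w_k]\times[0,k]$, and fix a dyadic $M\ge4$ with $w_{Mk}\ge3w_k$ for all $k$.

A *$(W,m)$-cage* consists of the following open crossings:

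* vertical crossings of $[-2W,-W]\times[0,2m]$ and $[W,2W]\times[0,2m]$, called the walls;
* crossings of $[-2W,2W]\times[0,m]$ in both horizontal directions;
* a left-right crossing of $[-2W,2W]\times[m,2m]$.

If $W\asymp w_m$, a cage has probability at least $c$ by (B1).

**Lemma 5.** Suppose a $(W,m)$-cage is present and $\gamma_0$ is an open vertical crossing of $[-W,W]\times[0,m]$. Let $\gamma$ be an open path in $[-2W,2W]\times[m,2m]$ that visits $[-W,W]$, and that either crosses this box vertically or touches one of its lateral sides. Then the starting point of $\gamma_0$ is connected to $\ell_{2m}$ and to a vertex of $\gamma$.

*Proof.* The lower horizontal crossings lead from $\gamma_0$ to both walls by time $m$. If $\gamma$ meets neither wall, it stays strictly between them, so it crosses vertically. The upper crossing then meets the left wall and later $\gamma$. ∎

Let $\rho_n$ be the largest $|x|$ reached from the origin by time $n$.

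**Lemma 6.** Let $\mathbb P$ be admissible and let $m\le n\le L(p)$ be dyadic. Write $\theta_n=\mathbb P(0\to\ell_n)$ and $\pi(m,n)=\mathbb P([-w_m,w_m]\times\{m\}\to\ell_n)$.

**(A1)** $\mathbb P(0\to\ell_n\text{ inside }\Lambda_n)\ge c\theta_n$, and $\mathbb P(\rho_n\ge xw_n)\le Ce^{-cx}\theta_n$ for $x\ge1$.

**(A2)** $\theta_m\pi(m,n)\le C\theta_n$, and $\theta_{2n}\ge c\theta_n$. If $p\ge p_c$, the latter holds for all $n$.

**(A3)** For $x\geq1$, the probability that an open path of duration $n$ starts (or ends) in a given horizontal interval of length $xw_m$ is at most $Cx(m/n)^c$.

**(A4)** If $F$ is determined by the rows below time $m$, then $\mathbb P(F\mid0\to\ell_n)\le C\,\mathbb P(F\mid0\to\ell_m)^{1/2}$.

**(A5)** At $p_c$ we have $w_m\theta_m^2\le Cw_n\theta_n^2$. In particular $\theta_n(p_c)\ge cn^{-1/2}$.

*Proof.* Bounded scales only affect the constants.

(A1) Suppose $0$ is connected to the top or a lateral side of $\Lambda_n$, and the left and right halves of $\Lambda_n$ are crossed vertically. Then $0\to\ell_n$ inside $\Lambda_n$. Harris' inequality gives the first claim, and the second for $x=1$. Going further sideways requires an independent horizontal crossing, to which (B3) applies.

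(A2) Combine (A1), a $(w_m,m)$-cage, Lemma 5 and Harris' inequality. The bound $\theta_{2m}\ge c\theta_m$ uses only (B1).

(A3) By a union bound and symmetry, take the interval to be the base of $\Lambda_m$. Consider the edge-disjoint regions $\Lambda_{Mk}\setminus\Lambda_k$ for $k=m,Mm,\dots$ with $Mk\le n$. In each, the path has a subpath of extent $\ge w_k$ or duration $\ge k$. By (B2), each of these independent events has probability at most $1-c$.

(A4) Given the rows below $m$, the probability of reaching $\ell_n$ is at most $C(1+\rho_m/w_m)\pi(m,n)\mathbf 1_{0\to\ell_m}$. Apply Cauchy–Schwarz, (A1) and (A2).

(A5) A vertical crossing of $[0,w_n]\times[-n,n]$ meets $\ell_0$ in one of $Cw_n/w_m$ intervals of length $w_m$. Hence $c\le(w_n/w_m)\pi(m,n)^2$. Now use (A2). ∎

It follows that $L(p)<\infty$ for $p>p_c$, since otherwise (A3) would give $\theta(p)=0$. For $p<p_c$, finiteness follows from the exponential decay of $\theta_n(p)$ [D84], taking $m=n$ in (2.1).

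## 3. The effect of one strip on the edge

Let $s,T,n$ be even, with $s+T\le n$. In the strip between times $s$ and $s+T$, use coordinates with origin at $(r_s,s)$. Suppose the rows above the strip have parameter $q$.

Let $A=\zeta_s-r_s$. Let $B$ be an independent random set with the $\mathbb P_q$-law of $r_{n-s-T}-\zeta_{n-s-T}$. Thus $\max A=0=\min B$, and $A$, $B$ and the strip are independent. For $x\in2\mathbb Z$, let $\mathcal C_x$ be the event that $A$, at the bottom of the strip, is connected to $B+x$ at the top.

**Lemma 7.** Fix the rows below the strip and two configurations $\omega\le\omega'$ of the strip. Averaging over the rows above the strip on the left, and over $B$ on the right,
$$\mathbb E[r_n(\omega')-r_n(\omega)]=2\sum_{x\in2\mathbb Z}\mathbb P(\omega'\in\mathcal C_x,\ \omega\notin\mathcal C_x).$$

*Proof.* We have $r_n(\omega')-r_n(\omega)=2\sum_{y\in2\mathbb Z}\mathbf 1\{r_n(\omega)<y\le r_n(\omega')\}$. Let $D_y$ be the set of points of $\ell_{s+T}$ connected to $[y,\infty)\times\{n\}$. Then $r_n\ge y$ exactly when $\zeta_s$ is connected to $D_y$ across the strip.

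The set $D_y$ has the law of $D_0+y$, and $D_0-\min D_0$ has the law of $B$. Replace $D_y$ by $D_0+y$ in each term, move the sum inside the expectation, and substitute $x=y+\min D_0-r_s$. ∎

Let $W=K_0w_T$, where $K_0$ is a large even constant. A *lower anchor* is an open vertical crossing of $[-W,W]\times[0,T]$ that starts in $A$. An *upper anchor* is an open vertical crossing of $[x-W,x+W]\times[0,T]$ that ends in $B+x$. Its probability does not depend on $x$.

**Lemma 8.** Let $q\in\{p,p_c\}$, let $2\le T\le L(p)$ be dyadic, and let $n$ be a multiple of $T$. If $q<p_c$, assume $n\le L(p)$. Under $\mathbb P_q$, for at least three quarters of the values $s\in\{0,T,\dots,n-T\}$, a lower anchor exists with probability at least $1/2$. The same holds for upper anchors.

*Proof.* Put $\Delta_s=r_{s+T}-r_s$. Restarting from a half-line gives $\mathbb E\Delta_s^+\le\mathbb Er_T^+\le Cw_T$. By (B3), monotonicity in $q$ and (2.2),
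$$\sum_s\mathbb E\Delta_s=\mathbb Er_n\ge-Cw_n\ge-C(n/T)w_T.$$
So the average over $s$ of $\mathbb E\Delta_s^-$ is at most $Cw_T$. For $K_0$ large, Markov's inequality gives $\mathbb P(\Delta_s<-W/2)\le1/4$ for three quarters of the values of $s$.

If $\Delta_s\ge-W/2$, take an open path from $A$ to $(\Delta_s,T)$. It is a lower anchor unless it crosses $[0,W]\times[0,T]$ or $[-W,-W/2]\times[0,T]$ from left to right. By (B3) this has probability at most $1/4$.

The claim for upper anchors follows by rotating the plane through $180^\circ$, which replaces $s$ by $n-s-T$. ∎

Call a strip *good* if both bounds hold. At least half of the strips are good. This remains true if the two bounds refer to different values of $q$.

## 4. Superdiffusivity

Let $p\ge p_c$. Only edges starting at some $(x,k)$ with $0\le k<n$ and $x\le k$ affect $r_n$. Order them by rows, and from right to left within each row. Let $\mathcal F_{<e}$ be generated by the edges before $e$, and $\mathcal F_s$ by the rows below time $s$.

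Write $\nabla_ef$ for the value of $f$ with $e$ open minus its value with $e$ closed, and put $a_e=\mathbb E[\nabla_er_n\mid\mathcal F_{<e}]\ge0$. The martingale decomposition of the variance (compare [NP]) reads
$$\operatorname{Var}(r_n)=p(1-p)\sum_e\mathbb E[a_e^2].\tag{4.1}$$
If $e$ starts at $(x,k)$, its *lag* is $d_e=r_k-x$. The lag is $\mathcal F_{<e}$-measurable.

**Proposition 9.** Let $T\le L(p)$ be large and dyadic, let $W=K_0w_T$, and let $n$ be a multiple of $T$. Then
$$\sum_e\mathbb E\big[a_e^2;\ W\le d_e\le13W\big]\ge c\,\frac nT\,w_T^2.$$

*Proof.* It suffices to show that each good strip contributes at least $cW^2$. Put $m=T/2$ and, in the coordinates of the strip, let
$$Q=[-11W,-2W]\times[0,m].$$
We arrange for the front to stay to the right of $Q$ until time $m$, and then to fall back onto paths coming from $Q$. Let $G$ be the intersection of four events.

1. An open path starting in $A$ crosses $[-W,W]\times[0,m]$ vertically.
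2. The box $[W,2W]\times[0,2m]$ is not crossed from left to right.
3. The box $[-10W,-9W]\times[m,2m]$ is not crossed from left to right.
4. The box $[-4W,3W]\times[m,2m]$ is $(W,m)$-quiet.

Given $\mathcal F_s$, the event $G$ does not depend on the configuration $\omega_Q$ in $Q$. By events 1 and 2, on $G$ the front stays in $[-W,W]$ during $[0,m]$. So on $G$, every $e\in Q$ has lag in $[W,13W]$. Define
$$Y=\sum_{x\in2\mathbb Z\cap[-7W,-6W]}\mathbb P(G\cap\mathcal C_x\mid\mathcal F_s,\omega_Q).$$

*The contribution of $Q$ dominates the variance of $Y$.* Work conditionally on $\mathcal F_s$, so that $Q$ is fixed. Since $\nabla_er_n\ge0$ and $d_e$ is $\mathcal F_{<e}$-measurable, for $e\in Q$ we have
$$a_e\mathbf 1\{W\le d_e\le13W\}\ge\mathbb E[\mathbf 1_G\nabla_er_n\mid\mathcal F_{<e}].$$
Lemma 7 gives $\mathbb E[\mathbf 1_G\nabla_er_n\mid\mathcal F_s,\omega_Q]\ge2\nabla_eY\ge0$. Let $\mathcal G_e\subset\mathcal F_{<e}$ be generated by $\mathcal F_s$ and the edges of $Q$ before $e$. Jensen's inequality and the analogue of (4.1) for $Y$ give
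$$\mathbb E\sum_{e\in Q}a_e^2\,\mathbf 1\{W\le d_e\le13W\}\ \ge\ 4\,\mathbb E\sum_{e\in Q}\mathbb E[\nabla_eY\mid\mathcal G_e]^2\ \ge\ \mathbb E\operatorname{Var}(Y\mid\mathcal F_s).\tag{4.2}$$

*The variable $Y$ often vanishes.* On $G$, consider an open path from $A$ to $[-7W,\infty)\times\{2m\}$. At time $m$ it lies to the left of $2W$ by event 2. It avoids $[-3W,2W]$ by event 4 and (Q). It lies to the right of $-10W$ by event 3. So it passes through $[-10W,-3W]\times\{m\}$.

By (Q), this is impossible if $Q$ is $(W,m)$-quiet. Hence $Y=0$ with conditional probability at least $c$, and
$$\operatorname{Var}(Y\mid\mathcal F_s)\ge c\,\mathbb E[Y\mid\mathcal F_s]^2.\tag{4.3}$$

*The mean of $Y$ is large.* Fix $x$ in the sum. Consider three increasing events: event 1, an upper anchor, and a right-left crossing of $[-8W,W]\times[0,m]$. The last crossing meets the path of event 1 and later the upper anchor, so together they imply $\mathcal C_x$.

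Apply Harris' inequality given $A$ and $B$, and then average over these independent sets. Since the strip is good, the three events occur together with probability at least $c$. The upper anchor lies in $[-8W,-5W]\times[0,2m]$, so none of the three uses an edge involved in events 2–4. Events 2–4 are decreasing, and by (B2) they occur together with probability at least $c$.

Thus $\mathbb EY\ge cW$. Combining this with (4.2) and (4.3) finishes the proof. ∎

**Proof of Theorem 1(a).** By (B3) and (2.3), $\operatorname{Var}(r_n)\asymp w_n^2$. By (2.2), each number lies in boundedly many of the intervals $[K_0w_T,13K_0w_T]$ with $T$ dyadic. Put $v_j=w_{2^j}^2/2^j$. Take $n=2^J$, sum Proposition 9 over $T$, and use (4.1). This gives
$$v_J\ge c\sum_{j_0\le j<J}v_j\qquad(J>j_0).$$
The sums on the right therefore grow by a factor of at least $1+c$ at each step. Hence $v_J\ge c(1+c)^{J-j-1}v_j$ for $j_0\le j<J$, which is (a). ∎

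**Proof of Theorem 1(b).** Let $1\le k\le n$. By restarting from half-lines, $r_n$ is at most a sum of $k$ independent variables, each distributed as $r_j$ for some $j\le\lceil n/k\rceil$. By (B3) and Chernoff's bound,
$$\mathbb P(r_n\ge Ckw_{\lceil n/k\rceil})\le e^{-k}.$$
By (a), $kw_{\lceil n/k\rceil}\le Ck^{1/2-\varepsilon}w_n$. This proves the tail bound for $x\le Cn^{1/2-\varepsilon}$. For larger $x$ we have $xw_n>n$, so the probability is zero.

The laws of $r_n/w_n$ are tight, and by (2.3) every subsequential limit is nondegenerate. The right tail of such a limit is lighter than that of any nondegenerate Gaussian. The convergence of types theorem then excludes every other normalization. ∎

## 5. Stability below the correlation length

Let $p\ne p_c$ and $L=L(p)$. Put $p_-=\min(p,p_c)$ and $p_+=\max(p,p_c)$. Couple all admissible measures monotonically through independent uniform variables on the edges. Let $\omega^-\le\omega^+$ be the configurations with parameters $p_-$ and $p_+$.

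Let $\mathcal E(k,t)$ be the event that both of the following hold:

* in $\omega^+$, an open path from $\ell_{-k}$ to $\ell_{2t}$ passes through $[-w_k,w_k]\times\{0\}$;
* in $\omega^-$, the set $[-3w_k,3w_k]\times\{0\}$ is not connected to $\ell_t$.

**Proposition 10.** For large dyadic $k\le t\le L/8$,
$$\mathbb P(\mathcal E(k,t))\le C(t/k)^C(t/L)^c.$$

*Proof.* Write $\delta=\mathbb P(\mathcal E(k,t))$ and assume $\delta>0$. Take $T=8t$, $n=L$ and $W=K_0w_T$. Raise the parameter from $p_-$ to $p_+$ one strip at a time, from the bottom up. By (B3) and Lemma 7,
$$Cw_L\ge\mathbb E_{p_+}r_L-\mathbb E_{p_-}r_L=2\sum_{\text{strips}}\sum_x\mathbb P(\omega^+\in\mathcal C_x,\ \omega^-\notin\mathcal C_x).\tag{5.1}$$
Here $A$ is generated with $p_+$ and $B$ with $p_-$. In a good strip, each anchor exists in $\omega^+$ with probability at least $1/2$.

We claim that a good strip contributes at least $cw_t(k/t)^C\delta^C$ to (5.1). Since $w_L\le C(L/t)^{1-a}w_t$, the claim implies the proposition. Shift time so that the strip is $[-4t,4t]$.

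*The upper half.* Let $X$ be the set of points of $[-w_k,w_k]\times\{0\}$ reached by an $\omega^+$-open path in $[-2w_k,2w_k]\times[-k,0]$ that starts on the bottom or a lateral side of this box. Let $D$ be the second condition in the definition of $\mathcal E(k,t)$. Then $\mathcal E(k,t)$ implies both $D$ and $X\to\ell_{2t}$ in $\omega^+$.

Put $R=C_1w_t\lceil\log(2/\delta)\rceil$, where $C_1$ is a large multiple of $4$, so that $R\ge2W$. By (B3) and the pigeonhole principle, some interval $J\subset[-R/4,R/4]$ of length $w_t$ satisfies
$$\mathbb P(D,\ X\to J\times\{2t\}\text{ in }\omega^+)\ge\delta w_t/R.$$
Fix an even $x\in J$. Require in $\omega^+$ the part of an upper anchor in the time interval $[2t,4t]$. Require also a time-reversed $(W,t)$-cage centred at $x$, in the time interval $[t,3t]$. By Lemma 5, a connection from $X$ to $J\times\{2t\}$ then yields one from $X$ to $B+x$.

The event $D$ is determined by the rows below $t$. Conditioning on those rows and on $B$, and applying Harris' inequality, gives
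$$\mathbb P(D,\ X\to B+x\text{ in }\omega^+)\ge c\delta w_t/R,$$
with $c$ independent of $C_1$.

Let $D'$ be the event that $\omega^-$ has no left-right crossing of $[-R,-R/2]\times[0,4t]$. It fails with probability at most $Ce^{-cR/w_t}$. For $C_1$ large, this is less than half of the last bound. Therefore
$$U_x=D\cap D'\cap\{X\to B+x\text{ in }\omega^+\}\quad\text{satisfies}\quad\mathbb P(U_x)\ge c\delta^2.$$

*The lower half: closed edges.* Let $\mathcal K$ be the event that in $\omega^-$:

* $[W,2W]\times[-4t,0]$ is not crossed from left to right;
* for each dyadic $j\in[k,t)$, both boxes $\pm[2w_j,4w_{2j}]\times[-j,0]$ are $(w_j,j)$-quiet;
* both boxes $\pm[2w_t,R+w_t]\times[-t,0]$ are $(w_t,t)$-quiet.

Here the sign applies to the space coordinate. By (B2) and Harris' inequality,
$$\mathbb P(\mathcal K)\ge c(k/t)^Ce^{-CR/w_t}\ge c(k/t)^C\delta^C.$$
On $\mathcal K$, by (Q), every $\omega^-$-open path from $A$ meets $\ell_0$ in $(-\infty,-R]\cup[-3w_k,3w_k]$. On $D\cap D'$ it cannot continue to $B+x\subset[-R/4,\infty)$. Thus $\mathcal K\cap U_x$ implies $\omega^-\notin\mathcal C_x$.

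*The lower half: open edges.* Let $\mathcal O$ be the event that $\omega^+$ contains:

* a vertical crossing of $[-W,W]\times[-4t,-3t]$ starting in $A$, and crossings of this box in both horizontal directions;
* for each dyadic $j\in[k,t]$, a vertical crossing $\gamma_j$ of $[-w_j,w_j]\times[-4j,-j]$, and crossings of $[-w_j,w_j]\times[-2j,-j]$ in both horizontal directions;
* a $(w_k,k)$-cage in the time interval $[-2k,0]$.

By (B1) and goodness of the strip, $\mathbb P(\mathcal O)\ge c(k/t)^C$. On $\mathcal O$, rule (Sw) leads from $A$ to $\gamma_t,\gamma_{t/2},\dots,\gamma_k$ in turn, reaching $\gamma_k$ by time $-2k$. Lemma 5 then connects $A$ to every point of $X$. Thus $\mathcal O\cap U_x$ implies $\omega^+\in\mathcal C_x$.

*Conclusion.* Since $w$ is nondecreasing and $W\ge2w_t$, the edges that determine $\mathcal K$ are disjoint from those that determine $\mathcal O$ and $X$. Given $A$, $B$ and the rows above time $0$, both $\mathcal O$ and $U_x$ are increasing in $\omega^+$. Hence
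$$\mathbb P(\mathcal K\cap\mathcal O\cap U_x)\ge\mathbb P(\mathcal K)\,\mathbb P(\mathcal O)\,\mathbb P(U_x)\ge c(k/t)^C\delta^C.$$
Summing over even $x\in J$ proves the claim. ∎

**Proof of Theorem 2(b).** By (A2) we may take $n\le L$ large and dyadic. For dyadic $m$, let $\mathbb P^m$ have parameter $p_+$ below time $m$ and $p_-$ above it. Put $\Delta=\min(m,n/m)$. We claim that, for $\Delta$ large,
$$\mathbb P^m(0\to\ell_n)\ge(1-C\Delta^{-c})\,\mathbb P^{2m}(0\to\ell_n).\tag{5.2}$$

The errors are summable over dyadic $m$, uniformly in $n$. So for a large dyadic constant $m_0$, (5.2) gives
$$\mathbb P^{m_0}(0\to\ell_n)\ge c\,\mathbb P^{n/m_0}(0\to\ell_n).$$
The left side is at most $C\theta_n(p_-)$, since only boundedly many relevant edges have parameter $p_+$. The right side is at least $c\theta_{n/m_0}(p_+)\ge c\theta_n(p_+)$ by (A2). So it remains to prove (5.2).

Let $\omega\le\omega'$ have laws $\mathbb P^m$ and $\mathbb P^{2m}$. They differ only between times $m$ and $2m$. Below, $\theta_j$ and $\rho_j$ refer to $\omega'$, and $\widetilde{\mathbb P}$ denotes conditioning on $0\to\ell_n$ in $\omega'$. We must bound $\widetilde{\mathbb P}(0\not\to\ell_n\text{ in }\omega)$.

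Take dyadic $4\le\lambda\le\mu\le\sqrt\Delta$, and put $t=\lambda m$ and $k=m/\mu$. We distinguish whether or not $0\to\ell_t$ in $\omega$.

*Death after time $t$.* Suppose that in $\omega$ the origin reaches $\ell_t$ but not $\ell_n$. An $\omega$-open path to $\ell_t$ and an $\omega'$-open path to $\ell_n$ must then be disjoint during $[2m,t]$. By (A1) and (A4), $\widetilde{\mathbb P}(\rho_{2m}>xw_m)\le Ce^{-cx}$. Take $x=\log\lambda$. The BK inequality and (A3) bound the $\widetilde{\mathbb P}$-probability of this case by
$$Ce^{-cx}+Cx\lambda^{-c}\le C\lambda^{-c'}.\tag{5.3}$$

*Death by time $t$.* Let $F$ be the event that $0\not\to\ell_t$ in $\omega$ and $0\to\ell_{4t}$ in $\omega'$. Put $s=m/2$ and $R=w_m\log\mu$. By (A1), $\mathbb P(\rho_m>R)\le C\theta_m\mu^{-c}$.

Let $S\subset\ell_s$ be the set of points connected to $\ell_t$ in $\omega$. Call a gap between consecutive points of $S$ *active* if it contains a point of $[-R,R]$ connected to $\ell_m$. On $F\cap\{\rho_m\le R\}$, an $\omega'$-open path from $0$ to $\ell_{4t}$ meets $\ell_s$ at a point $y\in[-R,R]$. This point lies in an active gap, because $\omega=\omega'$ below time $m$.

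Paths to $\ell_m$ from different gaps are disjoint. Indeed, they are separated by an open path from $S$ to $\ell_t$, which neither can touch. By (B2) and (Q), an interval of length $w_m$ in $\ell_s$ reaches $\ell_m$ with probability at most $1-c$. By the BK inequality, the expected number of active gaps is therefore at most $C\log\mu$.

The active gaps depend only on the rows above $s$. By independence, (A2) and (A3), the origin reaches a given interval of length $8w_k$ in $\ell_s$ with probability at most $C\theta_{s/2}\,\mu^{-c}\le C\theta_m\mu^{-c}$. So the probability that it reaches a point within distance $4w_k$ of an endpoint of an active gap is at most $C\theta_m\mu^{-c}\log\mu$.

In the remaining case, $y$ is at distance more than $4w_k$ from $S$. Choose $z\in2w_k\mathbb Z$ with $|y-z|\le w_k$. Since $\omega^-\le\omega\le\omega'\le\omega^+$, the translate of $\mathcal E(k,t)$ by $(z,s)$ occurs. So does the independent event $0\to\ell_{s-k}$, which has probability at most $C\theta_m$. There are at most $C\mu\log\mu$ choices of $z$.

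We have $t/k\le\mu^2$ and $t/L\le\mu/\Delta$. Adding the three contributions and using Proposition 10 gives
$$\mathbb P(F)\le C\theta_m\big(\mu^{-c}+\mu^C\Delta^{-c}\big).$$
By (A2), $\theta_m\le C\lambda^C\theta_{4t}$. Apply (A4) at time $4t$; its proof allows $F$ to depend on the coupling variables in the earlier rows. Together with (5.3) this yields
$$\widetilde{\mathbb P}(0\not\to\ell_n\text{ in }\omega)\le C\lambda^{-c}+C\lambda^C\big(\mu^{-c}+\mu^C\Delta^{-c}\big)^{1/2}.$$
Choose $\mu$ to be a small power of $\Delta$, and then $\lambda$ a small power of $\mu$. This proves (5.2). ∎

## 6. Beyond the correlation length

We now prove the rest of Theorem 2. Let $(m,L)$ satisfy (2.1). By (B4), $m\asymp w_L$.

### 6.1 The subcritical side

Let $p<p_c$. Tile the plane by cells of size $3m\times3L$. Call a cell *bad* if the $3\times3$ block of cells around it is not $(3m,3L)$-quiet. By covering, this has probability at most $C\eta$, with $C$ an absolute constant. These events have a fixed finite range of dependence.

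If an open path joins two cells at distance at least $3$, every cell it visits is bad. For $\eta$ small, a Peierls estimate shows that two given cells at distance $d$ are joined with probability at most $Ce^{-d}$. In particular
$$\theta_n(p)\le Ce^{-cn/L}.\tag{6.1}$$

If $v\notin\Lambda_{Mk}$, the boxes $\Lambda_k$ and $v-\Lambda_k$ are disjoint. So (A1) at $p_c$ gives $\mathbb P_p(0\to v)\le C\theta_k(p_c)^2$. If $v=(x,n)\notin\Lambda_{ML}$, the BK inequality also accounts for the middle of the path:
$$\mathbb P_p(0\to v)\le C\theta_L(p_c)^2\,e^{-c(|x|/w_L+n/L)}.$$
Summing over $v$ and using (A5),
$$\chi(p)\le C\sum_{k\le L\text{ dyadic}}k\,w_k\,\theta_k(p_c)^2\le CLw_L\theta_L(p_c)^2.$$

For the lower bound we argue as in [S]. Let $v=(x,n)$, with $L/2\le n\le L$ and $|x|\le w_L$. Take a forward path from $0$ and a backward path from $v$, each of duration $n$ and each staying within $w_L$ of its endpoint. Join them by (Sw). By (A1), (B1), Harris' inequality and Theorem 2(b),
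$$\mathbb P_p(0\to v)\ge c\theta_L(p)^2\ge c\theta_L(p_c)^2.$$
Summing over these $v$ proves Theorem 2(d).

### 6.2 Speed and percolation probability

Let $p>p_c$. To each $(i,j)\in\mathbb L$ associate the box $[2mi,2mi+m]\times[2jL,(2j+3)L]$. Declare an edge of this coarse lattice open if the corresponding chaining step succeeds, including both vertical crossings. The coarse edges have a fixed finite range of dependence and density at least $1-4\eta$.

By [LSS], for $\eta$ small they dominate independent oriented percolation with a fixed parameter close to $1$. For that model $\mathbb P(r_j<j/2)\le Ce^{-cj}$ [D84, §11]. Hence, for some constant $c_1>0$,
$$\mathbb P_p\big(\exists k\ge n:\ r_k<c_1kw_L/L\big)\le Ce^{-cn/L}.\tag{6.2}$$
Together with (B3), this gives $c_1w_L/L\le\alpha(p)\le\mathbb E_pr_L/L\le Cw_L/L$.

Next we show that
$$\mathbb P_p(n<\tau<\infty)\le C\theta_L(p)e^{-cn/L}\qquad(n\ge L).\tag{6.3}$$
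We may assume $n\ge2L$. Let $x$ be an even integer close to $c_1nw_L/(4L)$, and condition on $0\to\ell_L$. By (A1) and (6.2), the following hold outside an event of conditional probability $Ce^{-cn/L}$:

* $\rho_L\le x$;
* for every $k\ge n$, an open path joins $(-\infty,-x]\times\{L\}$ to $[2,\infty)\times\{k+1\}$, and another joins the mirror images of these sets.

Any open path from $\xi_L$ to $\ell_k$ meets one of these two paths. So survival to time $k$ implies survival to time $k+1$, for every $k\ge n$. This proves (6.3).

For a large dyadic constant $K$, (A2) and (6.3) now give
$$\theta(p)=\theta_{KL}(p)-\mathbb P_p(KL<\tau<\infty)\ge\theta_L(p)\big(cK^{-C}-Ce^{-cK}\big)\ge c'\theta_L(p).$$
With Theorem 2(b), we obtain $\theta(p)\asymp\theta_L(p)\asymp\theta_L(p_c)$.

### 6.3 The decay rate

Estimates (6.1) and (6.3) give one half of Theorem 2(a). For the other half, on either side of $p_c$, require the following:

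* $0\to\ell_n$ inside $[-w_L,w_L]\times[0,n]$;
* the boxes $\pm[w_L,2w_L]\times[0,n+L]$ and $[-2w_L,2w_L]\times[n,n+L]$ are $(w_L,L)$-quiet.

These two requirements are independent, and together they imply $n<\tau<\infty$. By (A1), (B1), (Sw) and (B2), their joint probability is at least $c\theta_L(p)e^{-Cn/L}$. This proves Theorem 2(a).

### 6.4 The diffusion constant

Let $p>p_c$ and $\overline{\mathbb P}=\mathbb P_p(\,\cdot\mid\tau=\infty)$. Call $j$ a *break time* if $(r_j,j)$ starts an infinite open path. Kuczek [Ku] proved that under $\overline{\mathbb P}$ the space-time increments $(X_i,t_i)$ of the edge between break times are i.i.d. with all moments finite. Moreover
$$\alpha=\overline{\mathbb E}X_1/\overline{\mathbb E}t_1,\qquad\sigma^2=\overline{\mathbb E}(X_1-\alpha t_1)^2/\overline{\mathbb E}t_1.$$
Under $\mathbb P_p$ the same structure holds after an initial increment with finite moments. Standard renewal theory therefore gives $\operatorname{Var}_p(r_n)/n\to\sigma^2$. Proposition 9 with $T=L$, together with (4.1), yields $\sigma^2\ge cw_L^2/L$.

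For the upper bound, let $t^*$ be the first break time that is at least $L$. Wald's identities give
$$\sigma^2L\le\sigma^2\,\overline{\mathbb E}t^*=\overline{\mathbb E}(r_{t^*}-\alpha t^*)^2.\tag{6.4}$$

For $n\le L$, Theorem 2(b), (A5) and Section 6.2 give $\theta_n(p)\le C\theta(p)\,(L/(n+1))^{1/2}$. Combining this with (6.3), we get $\mathbb E_p[e^{b\tau/L}-1;\ \tau<\infty]\le Cb\,\theta(p)$ for small $b>0$. So for some constant $b>0$,
$$\mathbb E_p[e^{b\tau/L};\ \tau<\infty]\le1-\theta(p)/2.$$

Follow the cluster of $(r_L,L)$. If it dies at time $j$, follow the cluster of $(r_j,j)$, and continue until a cluster survives. The time $U$ spent on failed attempts is independent of $\mathcal F_L$, and $t^*\le L+U$. Summing a geometric series gives $\mathbb Ee^{bU/L}\le2$. Since $\overline{\mathbb P}\le C\,\mathbb P_p(\,\cdot\mid0\to\ell_L)$, we obtain
$$\overline{\mathbb P}(t^*>jL)\le Ce^{-cj}.$$

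Likewise $\overline{\mathbb P}(\rho_{jL}>C'jw_L)\le Ce^{-cj}$ for a large constant $C'$. To see this, use (A1) up to time $L$. Then restart from half-lines at multiples of $L$, and apply (B3) and Chernoff's bound.

Since $|r_{t^*}|\le\rho_{t^*}$ and $\alpha L\le Cw_L$, the right side of (6.4) is at most $Cw_L^2$. This completes the proof of Theorem 2. ∎

## 7. Strict improvement of the mean-field bounds

Let $\mathcal T_n=\{(x,k)\in\mathbb L:|x|\le k\le n\}$. For a finite set $S\ni0$, let $\partial S$ be the set of vertices of $S$ with an out-neighbour outside $S$. Following Duminil-Copin and Tassion [DT], put
$$\varphi_q(S)=\sum_{u\in\partial S}\mathbb P_q(0\to u\text{ inside }S).$$
The mean-field bound $\beta\le1$ comes from the inequality $\varphi_q(S)\ge c$ for $q\ge p_c$. Planarity gives a polynomial gain.

**Lemma 11.** Let $p_c\le q\le p$, let $n\le L(p)$ be large, and put $h=\lceil n^{1/3}\rceil$. If $\mathcal T_h\subset S\subset\mathcal T_{n-1}$, then $\varphi_q(S)\ge cn^c$.

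*Proof.* On $\{0\to\ell_{2n}\}$, let $\Gamma$ be the leftmost open path from $0$ to $\ell_{2n}$. For $u\in\partial S$, let $F_u$ be the event that $0\to u$ inside $S$ and $u\to\ell_{2n}$. Considering the first exit of $\Gamma$ from $S$ gives
$$\theta_{2n}(q)\le\sum_{u\in\partial S}\mathbb P_q(F_u,\ u\in\Gamma).\tag{7.1}$$

Fix $u$. Its level lies in $[h,n)$. On $F_u$, let $\gamma$ be the *rightmost* open path from $0$ to $\ell_{2n}$ that passes through $u$ and stays in $S$ until $u$. Given $\gamma$, the edges with an endpoint strictly to the left of $\gamma$ are still independent with parameter $q$.

Use coordinates centred at $u$. Consider the scales $k\in[n^{1/6},n^{1/3}]$ that are powers of $M$. There are $J\ge c\log n$ of them. Put $W_k=Kw_k$, and call $k$ *regular* if $\gamma$ stays in $(-W_k,W_k)$ during $[-k,k]$.

If $k$ is not regular, one of the boxes $\pm[W_k/2,W_k]\times[-k,k]$ is crossed horizontally. These boxes are disjoint for different $k$. By (B3), the probability that $F_u$ holds and at least half of the scales are irregular is at most
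$$2^J(Ce^{-cK})^{J/2}\le n^{-3},$$
once $K$ is a large enough integer constant.

Now condition on $\gamma$. Complete the configuration to its left by an independent sample on all other edges. In this auxiliary configuration, consider at scale $k$ the event that there are:

* a right-left crossing of $[-2W_k,W_k]\times[-k,-k/2]$;
* a vertical crossing of $[-2W_k,-W_k]\times[-k,k]$;
* a left-right crossing of $[-2W_k,W_k]\times[k/2,k]$.

These events are independent for different $k$, and each has probability at least $c$ by (B1). If $k$ is regular, the three crossings contain a detour that leaves $\gamma$ before $u$, stays strictly to its left, and rejoins it after $u$. The detour is open in the original configuration, so $u\notin\Gamma$. Consequently
$$\mathbb P_q(F_u,\ u\in\Gamma)\le(1-c)^{J/2}\,\mathbb P_q(F_u)+n^{-3}\le n^{-c}\,\theta_n(q)\,\mathbb P_q(0\to u\text{ inside }S)+n^{-3}.$$

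Inserting this in (7.1) gives $\theta_{2n}(q)\le n^{-c}\theta_n(q)\varphi_q(S)+C/n$. By (A2) and (A5), $\theta_{2n}(q)\ge c\theta_n(q)\ge cn^{-1/2}$. The lemma follows. ∎

**Proof of Theorem 1(c).** Take $p=q=p_c$ and $S=\mathcal T_{n-1}$. Then $\varphi_q(S)=\mathbb E|\xi_{n-1}|$. ∎

**Proof of Theorem 3.** The boxes in (2.1) at scale $L=L(p)$ contain at most $CL^2$ edges. By the finite-size criterion, one of their crossing probabilities increases by at least $\eta$ between $p_c$ and $p$. Hence
$$L\ge c(p-p_c)^{-1/2}.\tag{7.2}$$
Theorems 1(a) and 2(c) give $\sigma^2(p)\ge cL^{2\varepsilon}$. With (7.2), this proves the second claim.

For the first claim, let $\mathcal S$ be the set of vertices of $\mathcal T_{L-1}$ that are not connected to $\ell_L$. The event $\{\mathcal S=S\}$ does not depend on the edges with both ends in $S$. On this event, an edge from $u\in S$ to a vertex outside $S$ is closed and pivotal for $0\to\ell_L$ whenever $0\to u$ inside $S$. As in [DT], Russo's formula gives
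$$\frac{d}{dq}\theta_L(q)\ge\sum_{S\ni0}\mathbb P_q(\mathcal S=S)\,\varphi_q(S).$$

Let $q\in[p_c,p]$. By Theorem 1(a), $h=\lceil L^{1/3}\rceil\le w_L$ for large $L$. So (B2) and (Q) give $\mathbb P_q(\mathcal S\supset\mathcal T_h)\ge c$. By Lemma 11, the derivative is at least $cL^c$. Integrating, and using Section 6.2 and (7.2),
$$\theta(p)\ge c\,\theta_L(p)\ge c(p-p_c)L^c\ge c(p-p_c)^{1-\varepsilon}.\qquad∎$$
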